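\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mgb}{\overline{\mathcal{M}}_g}
\newcommand{\Mbar}[2]{\overline{\mathcal{M}}_{#1,#2}}
\newcommand{\Gon}{\mathcal{M}^1_{g,d}}
\newcommand{\Grd}{\mathcal{G}^r_{g,d}}
\newcommand{\Hdg}{\mathcal{H}_{g,d}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\PGL}{PGL}

\title[The slope of Hurwitz space and Brill--Noether loci]{The slope of Hurwitz space and the Kodaira dimension of Brill--Noether loci}
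\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show the $d$-gonal locus in $\Mg$ has slope $O\big(g^2/(d\log g)^2\big)$, and that for fixed $r$ and large $g$ the space of curves with a $g^r_d$ has a component of general type throughout the range $-(1-o(1))g\le\rho<0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Grd$ be the moduli space of smooth complex curves of genus $g$ with a linear series of degree $d$ and dimension $r$, and let $\rho=g-(r+1)(g-d+r)$. For $r=1$ this space is birational to the Hurwitz space $\Hdg$, and its image in $\Mg$ is the $d$-gonal locus $\Gon$. For $r=2$ it contains, up to projectivities, the Severi variety $V_{d,g}$ of irreducible nodal plane curves. Mullane~\cite{Mullane} studied two questions about $\Hdg$: its Picard group and its birational type. The Picard rank conjecture has since been proved by Wen~\cite{Wen}, building on Landesman and Levy~\cite{LL}. We take up the second question, and the effective divisors that govern it, when $\rho<0$.

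In this range $\Grd$ does not dominate $\Mg$, so the theorem that $\Mg$ is of general type~\cite{HM},\cite{EH87} does not apply. It is classical that $\Hdg$ is unirational for $d\le5$ (see~\cite{AC}). Farkas and Mullane~\cite{FM} studied the canonical class of the cover of $\Hdg$ obtained by ordering the branch points. The closest result in the literature is due to Farkas~\cite{Farkas}, who showed that no subvariety of $\Mg$ of codimension at most $(g-1)/1250$ is uniruled for $g$ large.

For an irreducible closed subvariety $Z\subset\Mg$, define the \emph{slope}
$$s(Z):=\inf\{s: s\lambda-\delta\text{ is pseudo-effective on the normalisation of }\overline Z\}.$$
By~\cite{BDPP} this is the supremum of $\delta/\lambda$ over families of stable curves sweeping out $\overline Z$. The hyperelliptic locus has slope $8+4/g$~\cite{CH}, and in even genus the trigonal locus has slope $7+6/g$~\cite{DP}. Bakker and Grushevsky~\cite{BG} recently proved that
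\begin{equation}\label{eq:BG}
s(\Mg)\le C/(\log g)^2
\end{equation}
for an absolute constant $C$. This gives no information on a particular $Z$, which may lie in every divisor of small slope, as the hyperelliptic locus does. Our first theorem shows that the slope nevertheless tends to zero for all but a vanishing proportion of the gonalities.

\begin{thm}\label{thm:slope}
There is an absolute constant $C$ such that for all large $g$ and all $2\le d\le (g+1)/2$,
$$s(\Gon)\le C\Big(\frac{g}{d\log g}\Big)^2.$$
\end{thm}

The method applies to linear series of any fixed dimension, and it also determines the Kodaira dimension.

\begin{thm}\label{thm:kod}
For each $r\ge1$ there is a constant $C_r$ such that if $g\ge C_r$ and
$$-g+\frac{C_r\,g}{\sqrt{\log g}}\le\rho<0,$$
then $\Grd$ has a component of dimension $3g-3+\rho$ that is of general type and is generically finite onto its image $Z\subset\Mg$. Moreover, every irreducible closed subvariety of $\Mg$ containing $Z$ is of general type and has slope at most $C_r\,g^2/((g+\rho)\log g)^2$.
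\end{thm}

Asymptotically this is the whole range $\rho\ge-g+3$ in which Pflueger~\cite{Pflueger} constructed components of the expected dimension. For $r=1$ the leading term $-g$ cannot be improved, since the unirational space $\mathcal H_{g,5}$ has $\rho=-g+8$. For $r=2$ the component is the Severi variety.

\begin{cor}\label{cor:severi}
Fix $\varepsilon>0$. For $g$ large and $(\tfrac13+\varepsilon)g\le d\le g+1$, the variety $V_{d,g}/\PGL_3$ is of general type.
\end{cor}

Lang's conjecture predicts that rational and elliptic curves are not Zariski dense in a variety of general type. The slope bounds prove this for curves that carry a family of stable curves. They give an Arakelov inequality that does not involve the number of singular fibres.

\begin{cor}\label{cor:lang}
There is an absolute constant $C$ with the following property. For $g$ large, let $Z$ be either $\Gon$ with $Cg/\log g\le d\le(g+1)/2$, or a subvariety as in Theorem~\ref{thm:kod}. Then there is a proper closed subset $Z'\subset Z$ such that every non-isotrivial family of stable curves over a smooth projective curve of genus $q$, with general fibre in $Z\setminus Z'$, satisfies
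$$q\ge2\qquad\text{and}\qquad\deg\lambda\le\tfrac12(g-1)(q-1).$$
\end{cor}

We do not treat curves in the coarse moduli space that fail to lift to the stack, and Theorem~\ref{thm:slope} has no content for $d=o(g/\log g)$.

Our approach is to bound the multiplicity along $Z$ of an \emph{arbitrary} section $f$ of $\lambda^{k}$ of small slope. Following Weissauer's treatment of subvarieties of $\mathcal A_g$~\cite{Weissauer}, we restrict to $Z$ the first derivative of $f$ that does not vanish there. Each derivative costs $O(1/g)$ in weight, so we need a multiplicity of order $kg$.

The bound comes from chains of elliptic curves. A Riemann surface at which the Hodge norm of $f$ is nearly maximal can be pinched to such a chain along annuli of modulus about $1/g^2$. The maximum principle then shows that $f$ vanishes to order $O(kg^3)$ along the locus of chains. This bounds the degree of the leading coefficient of $f$ as a function of the attaching points. On the other hand, the closure of a Brill--Noether locus contains all the chains whose attaching points differ by torsion points of certain orders. If these orders are at least $N$, there are at least $N^2/2$ choices on each elliptic curve, and at one such chain the multiplicity is $O(kg^3/N^2)$.

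The analytic estimate is proved in \S\ref{sec:hodge}. In \S\ref{sec:slope} we bound the multiplicity, construct the components, and prove Theorem~\ref{thm:slope} and Corollary~\ref{cor:lang}. In \S\ref{sec:kod} we deal with the singularities of $Z$ and prove Theorem~\ref{thm:kod} and Corollary~\ref{cor:severi}.

Throughout, $g$ is large and $A\ll B$ means $A\le CB$ for an absolute constant $C$. Subvarieties are closed and irreducible. Divisor classes are taken on the stack $\Mgb$, where $\kappa=12\lambda-\delta$ is ample and $\lambda$ is nef. The class $\lambda$ is big on the closure of every subvariety of $\Mg$.

\section{The Hodge bundle and chains of elliptic curves}\label{sec:hodge}

A \emph{form of weight $k$} is a non-zero section $f$ of $\lambda^{k}$ on $\Mgb$. The versal deformation space of a stable curve has coordinates $(z,t)$, where $t_e$ smooths the node $e$. In a local frame we write
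$$f=\sum_a f_a(z)\,t^a .$$
Given weights $\ell_e>0$, define
$$v_\ell(f):=\min\Big\{\sum_e a_e\ell_e: f_a\not\equiv0\Big\}.$$
This is independent of the coordinates and is constant along a boundary stratum with labelled nodes.

For the rest of this section, let $f$ be a form of weight $k$ that vanishes to order at least $k$ along $\delta$. The Hodge metric has logarithmic singularities, so $\|f\|$ is bounded on $\Mg$. Fix a smooth curve $X$ with
$$\|f\|(X)\ge e^{-k}\sup\|f\|.$$
The next proposition adapts Siegel's classical bound on the order of vanishing of a cusp form.

\begin{prop}\label{prop:sturm}
Let $A_e\subset X$ be disjoint annuli of moduli $M_e$ whose core curves are essential and pairwise non-isotopic. Then $v_M(f)\le gk$ along the stratum obtained by pinching the core curves.
\end{prop}

\begin{proof}
By continuity we may shrink the annuli so that they have disjoint closures and analytic boundaries. Identify $A_e$ with $\{uu'=e^{-2\pi M_e},\ |u|,|u'|<1\}$. Replacing it by $\{uu'=t_e\}$ gives a holomorphic family of stable curves over the polydisc $|t_e|<1$. Pull this family back to the upper half plane by $t_e=e^{2\pi iM_e\zeta}$, so that the fibre at $\zeta=i$ is $X$. Put $\eta=\operatorname{Im}\zeta$, $v=v_M(f)$ and
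$$w(\zeta):=\log\|f\|-\tfrac12gk\log\eta+2\pi v\eta .$$

Locally $\|f\|=|F|(\det Y)^{k/2}$, where $F$ is holomorphic and $Y$ is the imaginary part of the period matrix $\tau(\zeta)$. By the Schwarz lemma for Siegel space, $Y^{-1/2}\tau'Y^{-1/2}$ has operator norm at most $1/\eta$. Hence
$$\Delta\log\det Y=-\operatorname{tr}\big(Y^{-1}\tau'Y^{-1}\overline{\tau'}\big)\ge-g/\eta^2=g\,\Delta\log\eta ,$$
and $w$ is subharmonic.

The half plane $\eta\ge\frac12$ maps into a compact subset of the polydisc. On it, a holomorphic frame of $\lambda$ has norm $O(\eta^{g/2})$, and the coefficient of $f$ in this frame is $O(e^{-2\pi v\eta})$. Thus $w$ is bounded above there, and the Phragm\'en--Lindel\"of principle gives $w(i)\le\sup_{\eta=1/2}w$. That is,
$$\log\|f\|(X)+2\pi v\le\log\sup\|f\|+\tfrac12gk\log2+\pi v .$$
So $\pi v\le k+\frac12gk\log 2$, which implies the claim.
\end{proof}

A \emph{chain} is a stable curve obtained from smooth genus one curves $E_1,\dots,E_g$ by gluing $q_j\in E_j$ to $p_{j+1}\in E_{j+1}$ for $j=1,\dots,g-1$.

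\begin{prop}\label{prop:annuli}
The surface $X$ contains disjoint annuli $A_1,\dots,A_{g-1}$, each of modulus $\gg1/g^2$, such that pinching their core curves gives a chain.
\end{prop}

\begin{proof}
The closed hyperbolic geodesics on $X$ of length at most $1/8$ have disjoint collars. Every monomial of $f$ has all $a_e\ge k$, so by Proposition~\ref{prop:sturm} the moduli of these collars sum to at most $g$. Rescale the metric conformally so that the thin part of each collar becomes a flat cylinder of a fixed circumference. The new metric has area $\ll g$, its curvature is bounded by an absolute constant, and its injectivity radius is $\gg1$.

Such a surface is uniformly bi-Lipschitz to a simplicial surface built from unit equilateral triangles: take the Delaunay triangulation of a fine net (see~\cite{BDG}). The number of triangles is $\ll g$. A uniformly bi-Lipschitz map changes moduli by a bounded factor, so we may work on this equilateral surface.

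Choose a spanning tree of the $1$-skeleton, and $2g$ further edges whose fundamental cycles form a basis of $H_1(X,\ZZ/2)$. Their intersection matrix has non-zero Pfaffian. By repeatedly expanding the Pfaffian, we can order these edges so that for every $j$ the first $2j$ cycles span a non-degenerate subspace. Let $\Gamma_j$ be the union of the tree and the first $2j$ edges. A regular neighbourhood of $\Gamma_j$ has first homology of rank $2j$ with non-degenerate intersection form. It therefore has genus $j$ and one boundary component.

For $0<t\le1/10$ the $t$-neighbourhood of $\Gamma_j$ is a regular neighbourhood, and its boundary has length $\ll g$. For $j=1,\dots,g-1$ put
$$A_j:=\Big\{x:\frac{j}{10g}<\operatorname{dist}(x,\Gamma_j)<\frac{j+1}{10g}\Big\}.$$
As $\Gamma_j\subset\Gamma_{j+1}$, these annuli are disjoint, and their core curves bound nested subsurfaces of genus $1,\dots,g-1$. Each $A_j$ has area $\ll1$, and each arc crossing it has length at least $1/(10g)$. Its modulus is the extremal length of the crossing arcs, and so is $\gg1/g^2$.
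\end{proof}

Together the two propositions bound the order of vanishing of $f$ along the locus of chains.

\begin{cor}\label{cor:chain}
The expansion of $f$ along the locus of chains has a non-zero term $f_at^a$ with $a_1+\dots+a_{g-1}\ll kg^3$.\qed
\end{cor}

\section{On the slope of Hurwitz space}\label{sec:slope}

\subsection{Multiplicities}
We isolate the property of Brill--Noether loci that we use.

\begin{defn}\label{def:smooth}
Let $1\le N\le g$. A subvariety $Z\subset\Mg$ \emph{smooths chains of order $N$} if there are integers $n_2,\dots,n_{g-1}\ge\max(N,2)$ with the following property. Take any chain in which $p_j-q_j$ has exact order $n_j$ for $2\le j\le g-1$, and any $w\in\ZZ_{>0}^{g-1}$. Then there is an arc through the origin of the deformation space of the chain, with general point in $Z$, along which $t_1,\dots,t_{g-1}$ vanish to orders proportional to $w$.
\end{defn}

If $Z$ has this property, then so does every subvariety containing $Z$.

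\begin{prop}\label{prop:mult}
Let $f$ be a form of weight $k$ vanishing to order at least $k$ along $\delta$. If $Z$ smooths chains of order $N$, then
$$\mult_Z(f)\ll kg^3/N^2 .$$
\end{prop}

\begin{proof}
Expand $f$ along the locus of chains. Choose $w\in\ZZ_{>0}^{g-1}$ in a general direction close to $(1,\dots,1)$. Then a unique exponent $a$ attains $v_w(f)$, and $\sum a_j\ll kg^3$ by Corollary~\ref{cor:chain}.

Each $t_j$ is well defined up to a unit, and restricts to a frame of the conormal bundle $\psi_{q_j}\otimes\psi_{p_{j+1}}$. Hence the leading coefficient $f_a$ is a non-zero global section of
$$\lambda^k\otimes\bigotimes_{j=1}^{g-1}(\psi_{q_j}\otimes\psi_{p_{j+1}})^{a_j}\qquad\text{on}\qquad\Mbar11\times(\Mbar12)^{g-2}\times\Mbar11 .$$
Fix general curves $E_1,\dots,E_g$, and let $q_j$ vary on $E_j$ for $2\le j\le g-1$. On a fibre of $\Mbar12\to\Mbar11$ both $\psi$ classes have degree one and $\lambda$ has degree zero. So $f_a$ restricts to a non-zero section of a line bundle on $E_2\times\dots\times E_{g-1}$ of degree $a_{j-1}+a_j$ on the factor $E_j$.

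An elliptic curve has at least $n^2/2$ points of exact order $n$. Hence there is a choice of $q_2$, with $p_2-q_2$ of order $n_2$, such that $f_a$ vanishes to order $\beta_2\le2(a_1+a_2)/N^2$ along the corresponding divisor. Divide by the $\beta_2$-th power of a local equation, restrict to the divisor, and repeat with $q_3$, and so on. (This is the Schwartz--Zippel argument with multiplicities; compare~\cite{DKSS}.) We arrive at a chain $C_0$ with the prescribed torsion orders, and a derivative $\partial^\beta$ in the coordinates $z$, such that
$$\partial^\beta f_a(C_0)\ne0\qquad\text{and}\qquad|\beta|\le\frac4{N^2}\sum_ja_j .$$

Restrict $\partial^\beta f=\sum_{a'}(\partial^\beta f_{a'})t^{a'}$ to the arc through $C_0$ given by Definition~\ref{def:smooth}. The term $a'=a$ has strictly smaller order than every other term. So $\partial^\beta f$ does not vanish identically over $Z$, and $\mult_Z(f)\le|\beta|$.
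\end{proof}

\subsection{Restricting forms}
Let $W$ be a normal projective variety with a family $\pi$ of stable curves whose moduli map is onto $\overline Z$. For a prime divisor $F\subset W$, the general fibre over $F$ has nodes of thickness $\ell_e=\ord_F(t_e)$. We put $v_F(f):=v_\ell(f)$, which is zero if that fibre is smooth.

\begin{prop}\label{prop:restrict}
Let $f$ and $Z$ be as in Proposition~\ref{prop:mult}. Let $D$ be an effective $\QQ$-Cartier divisor on $W$ whose coefficient along every $F$ is at most $v_F(f)$. Then $Ck(g/N)^2\lambda-D$ is pseudo-effective, for an absolute constant $C$.
\end{prop}

\begin{proof}
Let $m=\mult_Z(f)$. All derivatives of $f$ of order less than $m$ vanish on $\overline Z$. So the Taylor term of order $m$ is a non-zero section on $W$ of the pullback of $\lambda^k\otimes\Sym^m\Omega_{\Mgb}$. Since $\Omega_{\Mgb}(\log\delta)=\pi_*\omega^{2}$, we obtain a non-zero section
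$$\sigma\in H^0\big(W,\lambda^k\otimes\Sym^m\pi_*\omega^2\big).$$
In the frame $dz$, $dt/t$, its coefficients are constant multiples of the functions $t^\alpha\partial_t^\alpha\partial_z^\beta f$. These involve only monomials $t^a$ that occur in $f$. Hence $\sigma$ vanishes to order at least $v_F(f)$ along each $F$.

Let $B\to W$ be a smooth projective curve meeting the open set where the fibres are smooth and $\sigma\ne0$. Let $\mu$ be the maximal slope of a subbundle of $\pi_*\omega^2|_B$. The maximal slope of the $m$-th symmetric power is $m\mu$, so
$$D\cdot B\le k\,\lambda\cdot B+m\mu .$$
We bound $\mu$ as in Xiao~\cite{Xiao}. On a resolution of the surface over $B$, the maximal destabilising subbundle generates a line bundle $\omega^2(-E)$ with $E\ge0$. This bundle remains nef after subtracting $\mu$ times a fibre. Intersecting with the nef class $\omega$ gives $(2g-2)\mu\le2\kappa\cdot B\le24\lambda\cdot B$. Therefore
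$$D\cdot B\le\Big(k+\frac{12m}{g-1}\Big)\lambda\cdot B\ll k(g/N)^2\,\lambda\cdot B$$
by Proposition~\ref{prop:mult}. A class that is non-negative on all curves meeting a fixed dense open set is pseudo-effective~\cite{BDPP}.
\end{proof}

\begin{cor}\label{cor:slope}
If $Z$ smooths chains of order $N$, then $s(Z)\ll g^2/(N\log g)^2$.
\end{cor}

\begin{proof}
By~\eqref{eq:BG} there is a form of some weight $k$ vanishing to order $b\gg k(\log g)^2$ along $\delta$. Apply Proposition~\ref{prop:restrict} with $D=b\delta$ on a finite cover $W$ of $\overline Z$ that carries a family.
\end{proof}

\subsection{Limit linear series with large torsion}
We use the regeneration theorem of Eisenbud and Harris~\cite[Theorem 3.3]{EH86}. Over the versal deformation space of a curve of compact type, refined limit linear series form a scheme, and each of its components has dimension at least $3g-3+\rho$. Applying this to elliptic chains with torsion is standard (see~\cite{Pflueger}). What we need in addition is that all the torsion orders be large.

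\begin{prop}\label{prop:lls}
For each $r\ge1$ there is $c_r>0$ with the following property. If $\rho<0$ and $c_r(g+\rho)\ge1$, then $\Grd$ has a component $G$ of dimension $3g-3+\rho$ which is generically finite onto a subvariety that smooths chains of order $c_r(g+\rho)$.
\end{prop}

\begin{proof}
Fix integers $x_0>\dots>x_r=0$ such that
\begin{equation}\label{eq:generic}
\frac{x_l-x_i}{x_{i'}-x_i}\notin\ZZ\qquad\text{for all distinct }i,i',l.
\end{equation}
Put $h=g-d+r=(g-\rho)/(r+1)$. Let $N$ be the largest integer with $Nx_0+1\le(g+\rho)/(r+1)$. Taking $c_r$ small, we may assume that $N\ge c_r(g+\rho)$ and that $N$ is large in terms of $r$.

\emph{The vanishing sequences.} We move a vector $(y_0\ge\dots\ge y_r)$ from $(0,\dots,0)$ to $(h,\dots,h)$. Each step adds $1$ to one coordinate (a single step) or to two coordinates (a double step).
\begin{enumerate}
\item Use single steps to reach $Nx$.
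\item Make $-\rho$ double steps, using the pairs $\{0,1\},\{2,3\},\dots$ with indices modulo $r+1$. Throughout, $y_i-y_l$ differs from $N(x_i-x_l)$ by at most one. At the end, $y_0\le Nx_0+1-2\rho/(r+1)\le h$.
\item Use single steps to reach $(h,\dots,h)$.
\end{enumerate}
There are $(r+1)h+\rho=g$ steps, and the first and last are single. Let $I_j$ be the set of coordinates raised at step $j$. Put $u_i(j)=i+j-1-y_i$, where $y$ is the vector after $j-1$ steps. Each sequence $u(j)$ is strictly increasing, $u(1)=(0,\dots,r)$ and $u(g+1)=(d-r,\dots,d)$. Further, $u_i(j+1)=u_i(j)$ for $i\in I_j$, and $u_i(j+1)=u_i(j)+1$ otherwise.

At a double step $I_j=\{i,i'\}$ put $n_j=|u_i(j)-u_{i'}(j)|$. At a single step put $n_j=d+g+2$. Then $n_j\ge N$, and
\begin{equation}\label{eq:cong}
u_i(j)-u_l(j)\not\equiv0,1\pmod{n_j}\qquad\text{for }i\in I_j,\ l\notin I_j .
\end{equation}
At a single step this holds because $u(j)$ and $u(j+1)$ are strictly increasing. At a double step it follows from~\eqref{eq:generic} for large $N$.

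\emph{The limit series.} Take a chain $C_0$ in which $p_j-q_j$ has exact order $n_j$, choosing auxiliary points $p_1$ and $q_g$ with the same property. On $E_j$ put
$$L_j=\OO\big(u_i(j)p_j+(d-u_i(j))q_j\big),\qquad i\in I_j,$$
which is independent of $i$. For each $l$, the bundle $L_j$ has a unique section $\sigma_l$, up to scale, vanishing to order at least $u_l(j)$ at $p_j$ and at least $d-u_l(j+1)$ at $q_j$. By~\eqref{eq:cong} both orders are exact. The spans $\langle\sigma_0,\dots,\sigma_r\rangle$ therefore form a refined limit $g^r_d$ on $C_0$.

A nearby limit series on a nearby chain has the same vanishing sequences, by semicontinuity and the compatibility at the nodes. Counting dimensions, its $j$-th aspect contains for each $l$ a section with the vanishing orders of $\sigma_l$. This determines the aspect, and at a double step it forces $n_j(p_j-q_j)=0$. So our series is isolated in its fibre. Near it, the limit series on chains form a space of dimension $2g-2+\rho$.

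\emph{Smoothing.} Let $G_0$ be any irreducible germ of the Eisenbud--Harris scheme at this series. It has dimension at least $3g-3+\rho$, and the $g-1$ functions $t_j$ cut it down to dimension at most $2g-2+\rho$. So both bounds are equalities, and the $t_j$ are part of a system of parameters. In particular, the general point of $G_0$ is a series on a smooth curve, and $G_0$ is finite over its image.

The preimage in $G_0$ of the curve $s\mapsto(s^{w_1},\dots,s^{w_{g-1}})$ in $\CC^{g-1}$ has larger dimension than the locus $t=0$. It therefore contains an arc of the kind required in Definition~\ref{def:smooth}.

Finally, the chains with the given torsion orders are parameterised by a product of modular curves, which is irreducible. For each of the finitely many components of $\Grd$, the chains whose limit series lies in the closure of that component form a closed subset. These subsets cover the parameter space, so one component $G$ works for all the chains.
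\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
The space $\mathcal G^1_{g,d}$ is irreducible~\cite{AC} and $g+\rho=2d-2$. If $c_1(2d-2)\ge1$, the theorem follows from Proposition~\ref{prop:lls} and Corollary~\ref{cor:slope}. The remaining values of $d$ are bounded, and for these it suffices that $s(Z)\le12$ for every $Z$.
\end{proof}

The same two results give the slope bound in Theorem~\ref{thm:kod}. The next deduction uses the Bogomolov--Miyaoka--Yau inequality as in Vojta~\cite{Vojta}.

\begin{proof}[Proof of Corollary~\ref{cor:lang}]
In each case $s(Z)<1$, so a multiple of $\lambda-\delta$ is effective on the normalisation of $\overline Z$. Let $Z'$ be the union of its image in $Z$ and the non-normal locus. A family as in the statement then has $\deg\lambda>0$ and $\deg\delta\le\deg\lambda$.

If $q\ge1$, the minimal resolution $S$ of the total space is not ruled, so $K_S^2\le3c_2(S)$. Here $K_S^2=\deg\kappa+8(g-1)(q-1)$ and $c_2(S)=\deg\delta+4(g-1)(q-1)$. Hence
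$$8\deg\lambda\le\deg(\kappa-3\delta)\le4(g-1)(q-1).$$
This gives the bound and excludes $q=1$. The case $q=0$ reduces to $q=1$ by a base change.
\end{proof}

\section{On the Kodaira dimension of Brill--Noether loci}\label{sec:kod}

We have no control over the singularities of $\overline Z$, so we work on an arbitrary resolution and pull back differential forms from $\Mgb$. The difficulty comes from divisors whose limit curve has an automorphism of large order, as these may occur in $\delta$ with a very small coefficient. We treat them with a second form.

\subsection{Forms vanishing along reducible curves}
For a subcurve $Y$ of a stable curve, let $\chi(Y)=\deg\omega|_Y$. Consider the gluing maps
$$\Mbar hn\times\Mbar{h'}n\longrightarrow\Mgb,\qquad h+h'+n-1=g,\quad h\le h',\quad n\ge1,$$
and put $\chi=2h-2+n\ge1$. The next proposition is a dimension count in the manner of Tai~\cite{Tai}, whose method is also the starting point of~\cite{BG}.

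\begin{prop}\label{prop:tai}
There is a form $f$ of some weight $k$ that vanishes to order $\gg k(\log g)^2$ along $\delta$, and to order $\gg k\chi^2/n$ along every branch of the image of each of these gluing maps.
\end{prop}

\begin{proof}
We can multiply by a form given by~\eqref{eq:BG}, after taking powers to make the weights equal. So it suffices to find a section of $\kappa^m$ with multiplicity at least $mA$ along each image, where $A=10^{-4}\chi^2/n$.

By Mirzakhani~\cite{Mir07}, the Weil--Petersson volumes are
$$V_{h,n}(L)=\int_{\Mbar hn}\exp\Big(2\pi^2\kappa+\tfrac12\sum L_i^2\psi_i\Big).$$
Write $V_{h,n}=V_{h,n}(0)$. We use the inequalities
$$V_{h,n}(L)\le e^{\sum L_i/2}\,V_{h,n}\qquad\text{and}\qquad V_{h-1,n+4}\le V_{h,n+2}$$
from~\cite[\S3]{Mir13}. We also use the theorem of Mirzakhani and Zograf~\cite{MZ} that, for fixed $n$, the volume $V_{h,n}$ is asymptotic to a constant times $(2h-3+n)!\,(4\pi^2)^{2h-3+n}/\sqrt h$. The second inequality reduces any $n$ to $n\le3$. Hence $V_{h,n}\ll(\chi-1)!\,(4\pi^2)^\chi/\sqrt\chi$ uniformly in $h$ and $n$, and so
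$$\frac{V_{h,n}V_{h',n}}{V_{g,0}}\ll\binom{2g-2}{\chi}^{-1}.$$

The number of conditions imposed by one gluing map is at most
$$\sum_{|a|<mA}h^0\Big(\Mbar hn\times\Mbar{h'}n,\ m\kappa+\sum a_i(\psi_i+\psi_i')\Big).$$
As $\kappa$ is ample and the $\psi$ classes are nef, asymptotic Riemann--Roch applies. For large and divisible $m$, the ratio of this number to $h^0(\Mgb,m\kappa)$ is
$$\ll\frac{(2\pi^2)^n}{V_{g,0}}\int_{a\ge0,\ |a|\le A}V_{h,n}(2\pi\sqrt a)\,V_{h',n}(2\pi\sqrt a)\,da\ \ll\ \frac{(2\pi^2A)^n}{n!}\,e^{2\pi\sqrt{nA}}\binom{2g-2}{\chi}^{-1}.$$
Now $(2\pi^2A)^n/n!\le(2\pi^2nA)^n/(n!)^2\le e^{2\pi\sqrt{2nA}}$, and $\sqrt{nA}=\chi/100$. So the ratio is $\ll e^{\chi/6}\binom{2g-2}{\chi}^{-1}$.

There are at most $\chi+2$ gluing maps for each $\chi\le g-1$, and $\binom{2g-2}\chi\ge\max(2^\chi,2g-2)$. The sum of all the ratios therefore tends to zero as $g\to\infty$, and the required section exists.
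\end{proof}

\subsection{Automorphisms of the limit curve}
Let $\gamma$ be an automorphism of a stable curve $C_0$. Write its eigenvalues on $H^0(C_0,\omega^2)$ as $e^{2\pi i\alpha}$, with \emph{exponents} $\alpha\in[0,1)$. Let $\age^-(\gamma)$ be the sum of the $2g+400$ smallest exponents. Put $L=400!$, and let $S$ be the union of the components of $C_0$ on which $\gamma^L$ is the identity.

\begin{prop}\label{prop:age}
Suppose $\age^-(\gamma)<1$. Then $\chi(S)>g/2$, and if $C_0$ is smooth then $\gamma=1$.
\end{prop}

\begin{proof}
Call an exponent \emph{small} if it is less than $1/400$. The hypothesis implies that more than $2g$ exponents are small.

The space $H^0(C_0,\omega^2)$ embeds in $\bigoplus_YH^0(Y,\omega^2|_Y)$, where $Y$ runs over the normalised components. Suppose $Y$ has an orbit of length $o$, and $\gamma^o$ acts on it with order $\nu$. The Hurwitz bound for $Y$ punctured at the nodes gives $\nu\le42\chi(Y)$. An eigensection that vanishes at a general point vanishes on its whole orbit. So, as in~\cite[Proposition 3.1]{Farkas}, each eigenspace of $\gamma^o$ on $H^0(Y,\omega^2|_Y)$ has dimension at most
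$$1+2\chi(Y)/\nu\le44\chi(Y)/\nu .$$
The orbit of $Y$ thus contributes exponents in $\frac1{o\nu}\ZZ$, each with at most this multiplicity.

If $o\nu>400$, at most $88\,o\chi(Y)/400$ of these exponents are small. All such orbits together therefore contribute fewer than $g/2$ small exponents. Every other component lies in $S$ and contributes at most $3\chi(Y)$ exponents. Hence $2g<g/2+3\chi(S)$.

If $C_0$ is smooth, the same count gives $\nu\le400$, so every small exponent is zero. For $\nu\ge2$ the invariant subspace has dimension at most $2g-1$. Hence $\nu=1$.
\end{proof}

Now let $Z\subset\Mg$ have dimension at least $2g+400$, so that its general point has no automorphisms. Let $\widetilde Z\to\overline Z$ be a projective resolution, and let $F\subset\widetilde Z$ be a prime divisor with local equation $x$ at a general point. After a base change $x=s^M$, we obtain a map to the deformation space of a stable curve $C_0$. It is equivariant for $s\mapsto e^{2\pi i/M}s$ and some $\gamma_F\in\operatorname{Aut}(C_0)$. We normalise the thicknesses as $\ell_e=\ord_s(t_e)/M$, and put $v_F(f)=v_\ell(f)$.

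\begin{prop}\label{prop:thick}
Let $f$ be as in Proposition~\ref{prop:tai}. If $C_0$ is singular and $\age^-(\gamma_F)<1$, then $v_F(f)\gg k\log g$.
\end{prop}

\begin{proof}
Write $\gamma=\gamma_F$. The vanishing of $f$ along $\delta$ gives
\begin{equation}\label{eq:node}
v_F(f)\gg k(\log g)^2\,\ell_e\qquad\text{for every node }e.
\end{equation}
If both branches of a node $e$ lie in $S$, then equivariance gives $L\ell_e\in\ZZ$, and we are done.

Otherwise $S$ is a disjoint union of smooth components. Each node $e$ on $S$ is fixed by $\gamma^L$. Its other branch lies on a component $Y\not\subset S$, on which $\gamma^L$ acts with some order $\nu_e$. Equivariance now gives
$$\ell_e\ge\frac1{L\nu_e}.$$
If $Y$ meets $S$ in $n_Y$ points, then the quotient of the punctured curve $Y$ by $\gamma^L$ is a hyperbolic orbifold with at least $n_Y$ punctures. Its Euler characteristic has absolute value at least $\max(1/42,\,n_Y-2)\ge n_Y/84$. Therefore
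\begin{equation}\label{eq:RH}
\sum_{e\in Y\cap S}\nu_e\le84\,\chi(Y).
\end{equation}
Summing over $Y$ and using Proposition~\ref{prop:age} gives $\sum_{e\in S}\nu_e\le336\,\chi(S)$. So some component $U$ of $S$ satisfies $\sum_{e\in U}\nu_e\le336\,\chi(U)$.

Let $Y'$ be a connected component of the closure of $C_0\setminus U$. The $n$ nodes of $U\cap Y'$ divide $C_0$ into two connected subcurves. By~\eqref{eq:RH} and the choice of $U$, both subcurves have $\chi\gg\sum_{e\in U\cap Y'}\nu_e$. Let $\nu_-$ and $\nu_+$ be the least and greatest of these $\nu_e$. Then $\chi\gg n\nu_-$ and $\chi\gg\nu_+$, so Proposition~\ref{prop:tai} gives
$$v_F(f)\gg k\,\frac{\chi^2}{n}\min_{e\in U\cap Y'}\ell_e\gg k\,\nu_-.$$
On the other hand, \eqref{eq:node} gives $v_F(f)\gg k(\log g)^2/\nu_-$. The geometric mean of the two bounds is the claim.
\end{proof}

\subsection{The canonical class}
The following criterion uses ages as in the Reid--Tai analysis of Harris and Mumford~\cite{HM}.

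\begin{prop}\label{prop:gt}
There is an absolute constant $C$ with the following property. If $Z\subset\Mg$ has dimension at least $2g+400$ and smooths chains of order $N\ge Cg/\sqrt{\log g}$, then $Z$ is of general type.
\end{prop}

\begin{proof}
Let $p=\dim Z$. Let $D\subset\widetilde Z$ be the sum of the prime divisors $F$ for which $C_0$ is singular and $\age^-(\gamma_F)<1$. Choose a finite normal cover $\varphi:W\to\widetilde Z$ carrying a family $\pi$ of stable curves.

Let $f$ be as in Proposition~\ref{prop:tai}. By Propositions~\ref{prop:restrict} and~\ref{prop:thick}, there is an absolute constant $C'$ such that $C'(g/N)^2\lambda-(\log g)D$ is pseudo-effective. Hence for $C$ large,
\begin{equation}\label{eq:first}
\tfrac12\lambda-D\quad\text{is pseudo-effective.}
\end{equation}

Pulling back differential forms gives a non-zero rational map
$$\textstyle\bigwedge^p\pi_*\omega^2=\bigwedge^p\Omega_{\Mgb}(\log\delta)|_W\dashrightarrow\varphi^*\OO(K_{\widetilde Z}+D).$$
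We claim that it is regular. As $W$ is normal, it suffices to check this over each prime divisor $F\subset\widetilde Z$.

Choose a frame of $\Omega(\log\delta)$ on the deformation space of $C_0$ consisting of eigenvectors for $\gamma_F$. By equivariance, an eigenvector of exponent $\alpha$ pulls back to $x^\alpha$ times a logarithmic form. So a wedge of $p$ frame vectors has order at least $\age^-(\gamma_F)-1$ along $F$. This is enough if $\age^-(\gamma_F)\ge1$ or if $F\subset D$. In the remaining case $C_0$ is smooth, and $\gamma_F=1$ by Proposition~\ref{prop:age}. Then the map to the deformation space exists without base change, and regular forms pull back to regular forms. This proves the claim.

Restrict to a curve $B$ through a general point of $W$. The bundle $\pi_*\omega^2|_B$ has rank $3g-3$ and degree $(\kappa+\lambda)\cdot B$. In the proof of Proposition~\ref{prop:restrict} we saw that its subbundles have slope at most $\kappa\cdot B/(g-1)$. So every line bundle quotient of its $p$-th exterior power has degree at least
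$$(\kappa+\lambda)\cdot B-(3g-3-p)\,\frac{\kappa\cdot B}{g-1}\ \ge\ \lambda\cdot B .$$
By~\cite{BDPP}, the class $K_{\widetilde Z}+D-\lambda$ is pseudo-effective. Adding~\eqref{eq:first} shows that $K_{\widetilde Z}-\frac12\lambda$ is pseudo-effective. As $\lambda$ is big, so is $K_{\widetilde Z}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kod}]
Let $G$ be the component given by Proposition~\ref{prop:lls}, and let $Z$ be the closure of its image. Every subvariety containing $Z$ smooths chains of order $c_r(g+\rho)$ and has dimension at least $2g-3+(g+\rho)$. For $C_r$ large, Proposition~\ref{prop:gt} shows that it is of general type, and Corollary~\ref{cor:slope} bounds its slope. As $G$ is generically finite over $Z$, it is also of general type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:severi}]
Here $r=2$ and $\rho=3d-2g-6$. The case $\rho\ge0$ is standard. The variety $V_{d,g}/\PGL_3$ then dominates $\Mg$, and its fibre over a very general curve is finite or birational to $W^2_d$. As $\rho<g$, this is a proper subvariety of a simple abelian variety, so it is of general type~\cite{Ueno}. Since $\Mg$ is of general type, so is the total space~\cite{Viehweg}.

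If $\rho<0$, then Theorem~\ref{thm:kod} applies for large $g$, and it remains to identify $G$. As $G\to\Mg$ is generically finite, a general member of $G$ cannot be moved on its curve. So it has no base points, and it does not map the curve onto a rational plane curve of degree at least three.

It does not map onto a conic either. Otherwise it would be the symmetric square of a pencil, and the vanishing sequences of its limits would be arithmetic progressions. At a double step this contradicts~\eqref{eq:generic}.

Finally, multiple covers of curves of positive genus depend on at most $2g-2<\dim G$ moduli. So a general member of $G$ is birational onto its image. The image is nodal and the Severi variety is irreducible~\cite{AC},\cite{Harris}, so $G$ is birational to $V_{d,g}/\PGL_3$.
\end{proof}

\end{document}
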